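\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\e{\epsilon}
\def\g{\gamma}
\def\la{\lambda}
\newcommand{\SC}{\mathbb{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\interior}{int}

\title{Universal carpets and sharp embeddings for quasiconformal trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30L05; Secondary 30L10, 28A80, 05C05}
\keywords{Quasiconformal tree, bi-Lipschitz embedding, quasisymmetric embedding, universal space, Assouad dimension, Sierpi\'nski carpet}

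\begin{document}

\begin{abstract}
We prove that a quasiconformal tree bi-Lipschitz embeds into $\R^N$, $N\geq2$, if and only if its Assouad dimension is less than $N$. The analogous criterion holds for a family of planar self-similar carpets whose dimensions tend to $1$. As a consequence, each of these carpets, the standard Sierpi\'nski carpet among them, contains a quasiconvex quasisymmetric copy of every quasiconformal tree, with no assumption on valence or branch separation. No metric tree has this property. These results answer a question of Kinneberg and solve the planar embedding problem of Bonk and Meyer.
\end{abstract}

\maketitle

\section{Introduction}

A space is \emph{universal} for a class of spaces if it contains a copy of each of them. The Sierpi\'nski carpet, for instance, is topologically universal for planar curves. We study the quasisymmetric and bi-Lipschitz versions of this notion for \emph{metric trees}, that is, for non-degenerate locally connected metric continua without simple closed curves. A metric tree $(T,d)$ is a \emph{quasiconformal tree} if
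\begin{itemize}
\item it is \emph{doubling}: balls are covered by boundedly many balls of half the radius;
\item it is \emph{bounded turning}: for some $B\geq1$, the arc $[x,y]$ between any two points has diameter at most $B\,d(x,y)$.
\end{itemize}

Kinneberg \cite{Kin} showed that such trees have conformal dimension $1$, and Bonk and Meyer \cite{BM20} showed that they are quasisymmetric to geodesic trees. Each of the two papers poses an embedding problem. Kinneberg \cite[Question 1]{Kin} asked whether every quasiconformal tree of Assouad dimension less than $2$ bi-Lipschitz embeds into the plane. Bonk and Meyer \cite[Section 10]{BM20} asked whether every quasiconformal tree quasisymmetrically embeds into the plane, preferably with quasiconvex image and with a John domain as complement. Here a set is \emph{quasiconvex} if its points can be joined within it by paths of length comparable to their distance.

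The known answers to the second question assume \emph{uniform branch separation} \cite{BM22}. The \emph{height} of a branch point $x$ is the diameter of the third largest component of $T\setminus\{x\}$, and the assumption is that the distance of two branch points is at least a fixed multiple of the smaller height. Chrontsios-Garitsis, Ioannidis, and Vellis \cite[Theorem 1.3]{CGIV} constructed, for each $n$, a self-similar Ahlfors regular tree of dimension close to $1$ which is quasisymmetrically universal for quasiconformal trees with uniform branch separation and valence at most $n$. Their trees are quasisymmetric to quasiconvex planar trees. Under the same separation assumption, Ioannidis and Vellis \cite{IV} obtained planar models with a prescribed cyclic order of branches, and they record the general problem as open.

Our aim is to remove the restrictions on both separation and valence. By \cite[Theorem 1.1]{CGIV}, the universal space then cannot be a quasiconformal tree. In fact it cannot be a tree of any kind, which answers the first part of \cite[Question 1.10]{CGIV} in the negative.

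\begin{thm}\label{thm:notree}
For every countable family of metric trees there is a geodesic tree of valence $3$ and Assouad dimension $1$ that quasisymmetrically embeds into no member of the family.
\end{thm}

We therefore use carpets. Given an integer $p\geq3$, divide $[0,1]^2$ into $p^2$ equal squares, retain the $4p-4$ squares that touch the boundary, and repeat in each retained square. The limit set $\SC_p$ is self-similar and Ahlfors regular of dimension $\log(4p-4)/\log p$, which tends to $1$ as $p\to\infty$. The standard Sierpi\'nski carpet is $\SC_3$.

A \emph{rotation system} on a tree is a choice of cyclic order of the branches at each branch point. A planar embedding \emph{realizes} it if any three arcs that leave a point through distinct branches are mapped to arcs in the prescribed counterclockwise order.

\begin{thm}\label{thm:main}
Let $p\geq3$ and $\e>0$. Every quasiconformal tree admits a quasisymmetric embedding into $\SC_p$ whose image is quasiconvex and has Assouad dimension less than $1+\e$. The embedding can be chosen to realize any given rotation system.
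\end{thm}

Thus the class of all quasiconformal trees has planar self-similar universal spaces of dimension arbitrarily close to $1$. Dimension $1$ is impossible, because all quasisymmetric images of the antenna sets of Bishop and Tyson \cite{BiT} have Hausdorff dimension greater than $1$. The complement of a planar bounded turning tree is a John domain \cite[Theorem 4.5]{NV}, so every part of the question of Bonk and Meyer has a positive answer.

\begin{cor}
Every quasiconformal tree is quasisymmetrically equivalent to a quasiconvex tree in $\R^2$ whose complement is a John domain.
\end{cor}

We deduce Theorem \ref{thm:main} from a sharp bi-Lipschitz result. We write $\dim_A$ for the Assouad dimension.

\begin{thm}\label{thm:BL}
Let $K$ be a carpet $\SC_p$ with $p\geq3$, or a cube $[0,1]^N$ with $N\geq2$. A quasiconformal tree $T$ bi-Lipschitz embeds into $K$ if and only if $\dim_AT<\dim_AK$. If $K$ is planar, the embedding can be chosen to realize any given rotation system.
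\end{thm}

\begin{cor}\label{cor:RN}
For $N\geq2$, a quasiconformal tree $T$ bi-Lipschitz embeds into $\R^N$ if and only if $\dim_AT<N$.
\end{cor}

The case $N=2$ answers Kinneberg's question. Embeddability into \emph{some} Euclidean space is due to Gupta, Krauthgamer, and Lee \cite{GKL} for doubling geodesic trees (see also \cite{LNP}), and to David, Eriksson-Bique, and Vellis \cite{DEBV} for quasiconformal trees. Corollary \ref{cor:RN} determines the optimal dimension. The same criterion was known for quasicircles when $N=2$ \cite{HM} and for ultrametric spaces \cite{LM,Luo}. In contrast with Theorem \ref{thm:BL}, Eriksson-Bique and Garg \cite{EG} showed that the class of geodesic trees with given valence and separation constant has no bi-Lipschitz universal element.

Our last result concerns trees that already lie in the plane. Following \cite{IV}, a planar tree is \emph{semi-geodesic} if it is quasiconvex and each point other than a leaf is interior to a line segment contained in the tree. By \cite[Theorem 1.5]{IV}, a planar quasiconformal tree with uniform branch separation is carried by a quasiconformal map of $\R^2$ onto a semi-geodesic tree of dimension close to $1$. In \cite[Question 1.3]{IV} it is asked whether a semi-geodesic image always exists. Quasiconvexity and the dimension bound survive without separation, but the line segments do not.

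\begin{thm}\label{thm:planar}
\begin{enumerate}[(i)]
\item For every quasiconformal tree $T\subset\R^2$ and every $\e>0$ there is a quasiconformal map $F:\R^2\to\R^2$ such that $F(T)$ is quasiconvex and $\dim_AF(T)<1+\e$.
\item There is a quasiconformal tree $T\subset\R^2$ such that $F(T)$ is not semi-geodesic for any quasiconformal map $F:\R^2\to\R^2$.
\end{enumerate}
\end{thm}

Part (i) uses the extension theorem of the preprint \cite{IV}. No other result here depends on that paper.

We describe the idea behind Theorem \ref{thm:BL}. A piece of the tree, which has been assigned a region of $K$, is cut into \emph{bodies} joined by much smaller \emph{necks}. As in the ultrametric case \cite{LM,EG}, the gap between the dimensions provides a separate subregion for each body. The necks are stretched along thin wires that connect these subregions. Only finitely many wiring problems occur, so the stretching in one step is bounded. The main point is to keep it from accumulating. Once an arc has been stretched substantially, we do not reroute it: at the next step it follows the same wire, and is divided in proportion to length. Branches leave the wire sideways, and their points of attachment may be arbitrarily close to each other. This is why branch separation is not needed.

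\subsection*{Outline of the paper}
Section \ref{sec:prelim} fixes terminology, and Section \ref{sec:combs} proves Theorem \ref{thm:notree}. We cut trees in Section \ref{sec:cut} and solve the wiring problem in Section \ref{sec:layout}. The two constructions are combined in Section \ref{sec:BL} to prove Theorem \ref{thm:BL}. Section \ref{sec:dim} produces geodesic models of small Assouad dimension, and Section \ref{sec:final} completes the remaining proofs.

\section{Preliminaries}\label{sec:prelim}

We write $a\lesssim b$ if $a/b$ is bounded by a constant that depends only on the fixed data. A set is \emph{$r$-separated} if distinct points of it have distance at least $r$. A space is \emph{$(C,s)$-homogeneous} if, for $0<r\leq R$, each $r$-separated set of diameter at most $R$ has at most $C(R/r)^s$ points. The \emph{Assouad dimension} is the infimum of those $s$ for which this holds with some $C$. It is finite exactly for doubling spaces.

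\subsection{Quasisymmetric maps}
An embedding $f:(X,d)\to(Y,d')$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[ d(x,y)\leq t\,d(x,z)\quad\text{implies}\quad d'(f(x),f(y))\leq\eta(t)\,d'(f(x),f(z)). \]
If $X$ is connected and both spaces are doubling, it suffices to verify this for $t=1$ \cite[Theorem 10.19]{Hei}. A quasisymmetric embedding of a bounded connected space is H\"older continuous, and so is its inverse \cite[Corollary 11.5]{Hei}. Quasiconformal self-maps of $\R^2$ are quasisymmetric \cite[Theorem 11.14]{Hei}.

\subsection{Metric trees}
The components of $T\setminus\{x\}$ are the \emph{branches} at $x$. The point $x$ is a \emph{leaf}, a \emph{double point}, or a \emph{branch point} if there are one, two, or more branches, respectively. There are only countably many branch points \cite[Chapter V, (1.3)]{Why}, so double points are dense in every arc. A \emph{subtree} is a closed connected subset with more than one point.

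We call $d$ a \emph{diameter metric} if $d(x,y)=\diam[x,y]$ for all $x,y$. Geodesic metrics are examples. On a $B$-bounded turning tree, $(x,y)\mapsto\diam[x,y]$ is a diameter metric that is $B$-bi-Lipschitz equivalent to $d$ \cite[Section 2]{BM20}.

\begin{lem}\label{lem:count}
Let $T$ be a $(C,s)$-homogeneous tree with a diameter metric, and fix an integer $D_0\geq12^sC$. In a family of arcs of diameter at least $r$, any two of which share at most one point, at most $D_0$ arcs meet a given set $E$ with $\diam E\leq4r$.
\end{lem}

\begin{proof}
Shorten the arcs that meet $E$ so that they have diameter $r$ and still meet $E$. Fix $o\in T$, and let $a_i$ be the point at which paths from $o$ enter the $i$-th arc. This arc has an endpoint $b_i$ with $d(a_i,b_i)\geq r/2$. For $i\neq j$ write $[o,b_i]\cap[o,b_j]=[o,v]$. If both $a_i$ and $a_j$ were in $[o,v)$, the two arcs would share a non-degenerate arc. Hence $[b_i,b_j]$ contains $[a_i,b_i]$ or $[a_j,b_j]$. The points $b_i$ thus form an $r/2$-separated set of diameter at most $6r$.
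\end{proof}

\subsection{Tiles and diagrams}\label{sec:tiles}
Cutting $T$ at a finite set $V$ of double points produces \emph{tiles}, namely the closures of the components of $T\setminus V$. We use the following elementary facts; see \cite[Sections 2 and 5]{BM20}. Each tile $X$ is a subtree with boundary $\partial X=X\cap V$. Each point of $V$ lies in exactly two tiles and is a leaf of both. Two tiles share at most one point, and such a point is in $V$. An arc whose interior misses $V$ lies in one tile. A tile $X$ may be cut again, at double points in $X\setminus\partial X$. For distinct double points $y,z$ we denote by $T(y,z)$ the tile with boundary $\{y,z\}$.

A \emph{diagram} is a finite combinatorial tree whose vertices may also carry \emph{loose ends}, that is, edges with only one vertex. Loose ends count towards the degree. A cutting of a tile $X$ has a diagram: its vertices are the resulting tiles, its edges are the cut points, and its loose ends are the points of $\partial X$.

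A diagram is \emph{plane} if the edges and loose ends at each vertex are cyclically ordered. It can then be drawn in a closed disc, with these orders counterclockwise and the loose ends terminating on the boundary circle. This orders the loose ends cyclically.

In the same way, a rotation system on $T$ orders the boundary of each tile $X$ cyclically, since $\partial X$ is the set of leaves of the finite tree that it spans. (On fewer than three points a cyclic order carries no information.) The diagram of a cutting of $X$ is then plane, and the order of its loose ends is the order of $\partial X$. To see this, draw the finite tree spanned by $\partial X$ and the cut points, and contract the inner part of each tile to a vertex.

\section{Combs and the proof of Theorem \ref{thm:notree}}\label{sec:combs}

Let $\mathbf x=(x_n)_{n\in\N}$ satisfy $x_1=1/2$ and $0<x_n\leq x_{n-1}/n$ for $n\geq2$. The \emph{comb} $T_{\mathbf x}$ is obtained from $[-1,1]$ by attaching at $x_n$, for each $n\geq3$, a segment of length $x_{n-2}$, called the $n$-th \emph{tooth}. With the path metric it is a geodesic tree of valence $3$.

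\begin{lem}\label{lem:comb}
The comb $T_{\mathbf x}$ has Assouad dimension $1$.
\end{lem}

\begin{proof}
Let $E$ be a subtree of diameter at most $R$, and let $0<r\leq R$. If $E$ meets the teeth with indices $j<n$, then $x_n\leq x_j-x_n\leq R$. With at most one exception, the teeth of length at least $r$ that meet $E$ therefore satisfy $x_n\leq R$ and $x_{n-2}\geq r$. There are at most $3+\log_2(R/r)$ such indices. It follows that $E$ is covered by $\lesssim(R/r)(1+\log(R/r))$ balls of radius $2r$. Closed balls are subtrees, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:notree}]
Let $U_1,U_2,\dots$ be metric trees. For $h>0$, only finitely many branch points of $U_j$ have height at least $h$ \cite[Lemma 3.9]{BT}. They form a $\sigma_j(h)$-separated set for some $\sigma_j(h)>0$. Choose $\mathbf x$ recursively so that
\begin{equation}\label{eq:comb}
n\,x_n^{1/n}<\min_{j\leq n}\sigma_j(x_{n-1}^n/n)\qquad\text{for }n\geq2.
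\end{equation}
Suppose that $f:T_{\mathbf x}\to U_j$ is a quasisymmetric embedding. By the H\"older continuity of $f$ and $f^{-1}$, for all large $n$ we have
\[ d(x,y)^n/n\leq d(f(x),f(y))\leq n\,d(x,y)^{1/n}\qquad\text{whenever }d(x,y)\leq1. \]
Each of the three branches at $x_n$ contains a point at distance $x_{n-1}$ from $x_n$, and the same holds at $x_{n+1}$. An embedding sends distinct branches into distinct branches. Hence $f(x_n)$ and $f(x_{n+1})$ are distinct branch points of height at least $x_{n-1}^n/n$. Their distance is at most $n\,x_n^{1/n}$, contrary to \eqref{eq:comb}.
\end{proof}

\section{Cutting quasiconformal trees}\label{sec:cut}

In this section $T$ is a $(C,s)$-homogeneous tree with a diameter metric. With $D_0$ as in Lemma \ref{lem:count}, set
\[ \kappa=(4D_0+6)^{-1},\qquad\beta=3(D_0+3). \]
For $w>0$, call a double point $z$ a \emph{$w$-point} if there is a double point $z'$ with
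\begin{equation}\label{eq:neck}
d(z,z')\geq\kappa w\qquad\text{and}\qquad\diam T(z,z')\leq w.
\end{equation}
The following proposition adapts the decomposition of Bonk and Meyer \cite[Sections 3 and 4]{BM20}. It is important that $\beta$ does not depend on $w/r$.

\begin{prop}\label{prop:cut}
Let $0<w\leq r$, and let $X$ be a tile such that every subset of $\partial X$ of diameter at most $3\beta r$ has at most two points. Then there is an $r$-separated set $Z\subset X$ of $w$-points, all at distance at least $r$ from $\partial X$, that cuts $X$ into tiles of diameter at most $3\beta r$.
\end{prop}

\begin{lem}\label{lem:wpoint}
Every arc of diameter at least $w$ contains a $w$-point.
\end{lem}

\begin{proof}
Let $u$ be an endpoint. The function $d(u,\cdot)$ is continuous and non-decreasing along the arc. Choose double points $t_0,\dots,t_{D_0+1}$ on the arc with $2i\kappa w<d(u,t_i)<(2i+1)\kappa w$. They lie within $w/2$ of $u$, and $d(t_i,t_{i+1})>\kappa w$. If $\diam T(t_i,t_{i+1})>w$, this tile contains an arc of diameter at least $w/2$ starting at $t_i$. By Lemma \ref{lem:count}, this cannot happen for all $i\in\{0,\dots,D_0\}$.
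\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cut}]
Consider the $w$-points $z\in X$ such that $\dist(z,\partial X)\geq r$ and both components of $X\setminus\{z\}$ have diameter at least $\beta r$. Let $Z$ be a maximal $r$-separated set of such points, possibly empty.

Suppose that one of the resulting tiles $Y$ contains points $x,y$ with $d(x,y)>3\beta r$. Choose $u,v\in[x,y]$, in this order, with $d(x,u)=d(u,v)=\beta r$. Then $d(v,y)>\beta r$. For $1\leq i\leq D_0+3$, Lemma \ref{lem:wpoint} gives a $w$-point $t_i\in[u,v]$ with $(3i-1)r\leq d(u,t_i)\leq3ir$. These points are $2r$-separated, and both components of $X\setminus\{t_i\}$ have diameter at least $\beta r$.

By maximality there is $z_i\in Z\cup\partial X$ with $d(t_i,z_i)<r$. Replacing $z_i$ by the first point of $Z\cup\partial X$ on $[t_i,z_i]$, we may assume that $z_i\in\partial Y$. The points $z_i$ are distinct and form a set of diameter at most $2\beta r$. By hypothesis, at least $D_0+1$ of them are in $Z$. For each of these, the closure of the component of $X\setminus\{z_i\}$ that misses $Y$ contains an arc of diameter at least $\beta r/2$ starting at $z_i$. These arcs are disjoint, contrary to Lemma \ref{lem:count}.
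\end{proof}

We also need to divide an arc without losing any multiplicative constant.

\begin{lem}\label{lem:divide}
Let $y,z\in T$ and let $t_1,\dots,t_u>0$ satisfy $t_1+\dots+t_u<d(y,z)$. Then there are points $y=y_0,y_1,\dots,y_u=z$, in this order on $[y,z]$, such that $y_1,\dots,y_{u-1}$ are double points and $d(y_{i-1},y_i)>t_i$ for all $i$.
\end{lem}

\begin{proof}
Choose $\theta>1$ with $\theta(t_1+\dots+t_u)<d(y,z)$. Suppose that $i<u$ and $d(y_{i-1},z)>\theta(t_i+\dots+t_u)$. Pick a double point $y_i\in(y_{i-1},z)$ with $t_i<d(y_{i-1},y_i)<\theta t_i$. Then $d(y_i,z)>\theta(t_{i+1}+\dots+t_u)$, so we can continue. At the end, $d(y_{u-1},z)>t_u$.
\end{proof}

\section{Links and layouts}\label{sec:layout}

This section concerns only the target $K\subset\R^N$ of Theorem \ref{thm:BL}. Put $Q=\dim_AK>1$. If $K$ is a cube, we set $p=2$ and regard $K$ as the result of repeated dyadic subdivision in which everything is retained. If $K$ is a carpet, the open squares removed in its construction are called \emph{holes}. Their closures are pairwise disjoint.

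\subsection{Admissible segments}
Let $q=p^3$. An \emph{$n$-cube} is a closed cube of the grid $q^{-n}\Z^N$, and an \emph{$n$-cell} is an $n$-cube retained after $3n$ steps of the construction of $K$. Each $n$-cell contains $q^Q$ cells of the next level.

Choose integers $0<m_-<m<m_+<q-1$ whose three digits in base $p$ lie in $\{0,p-1\}$. In the planar case, number the rows and columns of $(n+1)$-cubes in an $n$-cell from $0$ to $q-1$. Those numbered $m_-$, $m$, or $m_+$ consist entirely of cells. Let $\Sigma\subset(0,1)$ be the set of numbers whose digits in base $q$ lie in $\{m_-,m,m_+\}$ and are eventually equal to $m$. In base $q$, put $\mu=0.mmm\ldots$ and $\mu_\pm=0.m_\pm mm\ldots$, and define
\[ \Sigma_n=q^{-n}(\Z+\Sigma),\qquad\Lambda_n=q^{-n}(\Z+\mu)^N. \]
Both sequences of sets increase with $n$, and every point of $(\Sigma_n)^N$ lies in $\Lambda_j$ for all large $j$. The set $\Sigma_n$ contains no $q$-adic rational. By changing a distant digit, we see that each of its points is a limit of points of $\Sigma_n$ from both sides.

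A segment parallel to a coordinate axis is \emph{$n$-admissible} if its $N-1$ constant coordinates lie in $\Sigma_n$ and every $n$-cube that meets it is a cell. By the choice of digits, it is then also $(n+1)$-admissible. In particular, it misses the closure of every hole.

\subsection{Links, tubes, and gates}
An \emph{$n$-edge} is an $n$-admissible segment of length $q^{-n}$ with endpoints in $\Lambda_n$. An \emph{$n$-link} $\la$ is either an $n$-edge, or the union of two perpendicular $n$-edges with a common endpoint, called the \emph{corner}. Its \emph{size} is $q^{-n}$, and its length $|\la|$ is $q^{-n}$ or $2q^{-n}$.

After scaling by $q^n$, translating by an integer vector, and permuting coordinates, an $n$-edge becomes $[\mu,1+\mu]\times\{\mu\}^{N-1}$. In these coordinates its \emph{tube} is
\[ [\mu,1+\mu]\times[\mu_-,\mu_+]^{N-1}. \]
The tube of a link with corner $v$ is the union of the tubes of its two edges and the cube $v+q^{-n}[\mu_--\mu,\mu_+-\mu]^N$. We denote the tube of $\la$ by $R(\la)$. Its two faces through the endpoints of $\la$ are its \emph{caps}.

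The tube of an $n$-link lies in the interior of the union of the two or three $n$-cells that meet the link. It is a union of cubes of the grid with vertex set $\Lambda_{n+1}$. If $N=2$, it is a rectangle or an L-shaped hexagon with $n$-admissible sides.

Fix an integer $D\geq2$ and a set $\Sigma'\subset\Sigma\cap(\mu_+,1)$ with $D$ elements. In the coordinates above, a \emph{side gate} of an edge is a point whose first coordinate is in $\Sigma'$, with one other coordinate in $\{\mu_-,\mu_+\}$ and the rest equal to $\mu$. The \emph{gates} of a link $\la$ are its two endpoints and the side gates of its edges. Near each gate, $R(\la)$ coincides with a half-space whose boundary passes through the gate. Side gates do not lie on the caps. If $N=2$, there are at least $D$ side gates on each side of $\la$.

For $k\geq1$, the \emph{$k$-subdivision} of an $n$-link $\la$ is its division into consecutive $(n+k)$-links $\la_1,\dots,\la_u$ in which the two $(n+k)$-edges at the corner, if there is one, form a single link.

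\subsection{Layouts}

\begin{definition}[Schemes]
A \emph{$k$-scheme} on a link $\la$ is a diagram $G$, with degrees at most $D$ and at most one loose end at each vertex, together with an injection $\phi$ from its loose ends to the gates of $\la$. If $N=2$, we require that $G$ be plane and that $\phi$ take the order of the loose ends to the counterclockwise order on $\partial R(\la)$.

A scheme may come with an \emph{axis}. This is a simple path $v_1,\dots,v_u$ in $G$, indexed like the $k$-subdivision of $\la$, such that $v_1$ and $v_u$ carry loose ends and the other $v_i$ do not. The map $\phi$ must send these two loose ends to the endpoints of $\la$ in $\la_1$ and $\la_u$, respectively.
\end{definition}

\begin{definition}[Layouts]
Let $k'>k$. A \emph{layout of depth $k'$} of a $k$-scheme on an $n$-link $\la$ assigns an $(n+k)$-link $\la_v$ to each vertex $v$, distinct gates $g(v,e)$ of $\la_v$ to the edges and loose ends $e$ at $v$, and an arc $\g_e$ from $g(v,e)$ to $g(v',e)$ to each edge $e=vv'$, subject to the following conditions.
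\begin{enumerate}
\item[(L1)] If there is an axis, then $\la_{v_i}=\la_i$, and for $e=v_iv_{i+1}$ the arc $\g_e$ degenerates to the common endpoint of $\la_i$ and $\la_{i+1}$. Every other $\g_e$ is non-degenerate and is divided into consecutive $(n+k')$-links. All the arcs $\g_e$ are pairwise disjoint and lie in $\interior R(\la)$.
\item[(L2)] The tubes of the links $\la_v$ and of the links in the arcs $\g_e$ lie in $R(\la)$ and have pairwise disjoint interiors.
\item[(L3)] If $e$ is a loose end at $v$, then $g(v,e)=\phi(e)$, this point is an endpoint of $\la_v$, and $R(\la_v)\cap\partial R(\la)$ is the cap of $R(\la_v)$ at $\phi(e)$. This cap meets a cap of $R(\la)$ only if the latter contains $\phi(e)$. All other tubes in (L2) miss $\partial R(\la)$.
\item[(L4)] If $N=2$, the gates $g(v,e)$ occur counterclockwise on $\partial R(\la_v)$ in the cyclic order given at $v$.
\end{enumerate}
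\end{definition}

\begin{prop}\label{prop:layout}
There are $c_0>0$ and $k_0\in\N$, depending only on $K$ and $D$, with the following property. For each $k\geq k_0$ there is $k_1=k_1(K,D,k)$ such that every $k$-scheme with at most $c_0q^{kQ}$ vertices has a layout of each depth $k'\geq k_1$.
\end{prop}

\begin{proof}
Up to scaling and translation there are finitely many links, and these similarities respect the cells within the tubes. For fixed $k$ there are finitely many schemes with the given bound on the number of vertices. It therefore suffices to find $c_0$ and $k_0$ for one $n$-link $\la$, and then $k_1$ for one scheme.

\emph{Step 1: placing the vertices.} If there is an axis, put $\la_{v_i}=\la_i$. The tubes of these links form a thin \emph{band} around $\la$, which meets $\partial R(\la)$ only in its two end caps. If a vertex $v$ off the axis carries a loose end $e$, let $\la_v$ be the segment of length $q^{-n-k}$ that enters $R(\la)$ perpendicularly at $\phi(e)$. For large $k$, every gate of $\la$ is in $\Lambda_{n+k}$, so $\la_v$ is an $(n+k)$-edge. Also for large $k$, the tubes of these edges are disjoint from each other and from the band, and satisfy (L3).

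Next, fix a cell in $\interior R(\la)\setminus\la$; if $N=2$, fix one on each side of $\la$. Such cells exist. Indeed, a short piece of $\la$ can be moved slightly to either side so that it remains admissible, and all small cubes that meet the new segment are cells. We take these cells of a common level $n+j$, with $j$ independent of $k$. For large $k$ they miss the tubes chosen so far.

Each fixed cell contains $q^{(k-1-j)Q}$ cells of level $n+k-1$. Each of the latter contains in its interior the tube of an $(n+k)$-edge, namely the edge between its subcells with indices $(m,m,\dots,m)$ and $(m+1,m,\dots,m)$. With $c_0=q^{-(j+1)Q}$, we can thus assign distinct edges of this kind to all remaining vertices. If $N=2$ and there is an axis, each remaining vertex lies to the left or right of the axis in a drawing of $G$, and we use the fixed cell on the corresponding side of $\la$.

The gates for loose ends and for edges of the axis are now prescribed. For all other edges we choose distinct side gates. If $N=2$, we choose them to satisfy (L4), which is possible because each side of a link has at least $D$ gates.

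\emph{Step 2: drawing the edges.} Let $\Omega=\interior R(\la)\setminus\bigcup_vR(\la_v)$. We claim that the pairs of gates belonging to edges off the axis can be joined by disjoint arcs that lie in $\Omega$ except for their endpoints.

If $N\geq3$, the complement of the band in $\interior R(\la)$ is connected, since its cross-sections are. The other tubes are disjoint boxes, which are interior or have one face on the boundary, so $\Omega$ is connected. It remains connected after finitely many polygonal arcs are removed, and we draw the arcs one at a time.

If $N=2$, draw $G$ in a closed disc. Thicken each vertex, together with its loose end if it has one, to a closed topological disc. Do this so that the discs of the axis form a band from boundary to boundary. Removing the band and the discs that meet the boundary leaves two Jordan domains if there is an axis, and one otherwise. The same is true for the tubes in $R(\la)$. By the condition on $\phi$ and by (L4), the points of attachment occur in the same order along corresponding boundary curves. By Step 1, corresponding domains contain the discs and tubes of the same vertices. The Schoenflies theorem for finitely connected domains now gives an orientation preserving homeomorphism of the disc onto $R(\la)$ which takes the disc of $v$ to $R(\la_v)$, and the point where $e$ leaves it to $g(v,e)$. The images of the edges prove the claim.

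If $K$ is a carpet, consider the closures of the holes that are removed in the first $3(n+k)$ steps and meet $R(\la)$. These finitely many disjoint squares miss $\partial R(\la)$ and all the tubes $R(\la_v)$, so they lie in $\Omega$. Surround them by disjoint, slightly larger squares in $\Omega$. Inside each larger square choose a small square that misses the arcs, and map it onto the closed hole by a homeomorphism supported in the larger square. This moves the arcs off the closed holes. In all cases, then, we may assume that every $(n+k)$-cube that meets an arc is a cell.

\emph{Step 3: making the arcs admissible.} The last condition persists in a neighborhood of the arcs. By approximation, we may therefore assume that each arc consists of finitely many segments parallel to the coordinate axes, and that no endpoint of these segments has a coordinate in $q^{-n-k}\Z$. The arcs then leave the gates perpendicularly.

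Let $A\subset\Sigma_{n+k}$ be the finite set of coordinates of all gates of the links $\la$ and $\la_v$, and of all vertices of the boxes that make up their tubes. Every component of $\R\setminus(A\cup q^{-n-k}\Z)$ contains infinitely many points of $\Sigma_{n+k}$. Hence there is an increasing homeomorphism $h$ of $\R$ that fixes $A\cup q^{-n-k}\Z$ pointwise and takes all coordinates of endpoints of our segments into $\Sigma_{n+k}$. The map $h\times\dots\times h$ preserves each $(n+k)$-cube, each of these tubes, and each gate. After applying it, all our segments are $(n+k)$-admissible, and their endpoints lie in $\Lambda_{n+k'}$ for all large $k'$.

Let $\g_e$ be the resulting arcs. Divide them into $(n+k')$-links, using a link with a corner at each turn. The arcs are fixed, simple, and disjoint. So, for large $k'$, the tubes of these links have disjoint interiors, lie in $\interior R(\la)$, and meet the tubes $R(\la_v)$ only in the caps at the ends of the arcs. This gives (L1)--(L4).
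\end{proof}

\section{Bi-Lipschitz embeddings and the proof of Theorem \ref{thm:BL}}\label{sec:BL}

We keep the notation of Section \ref{sec:layout}. The sufficiency in Theorem \ref{thm:BL} has the following quantitative form.

\begin{prop}\label{prop:BL}
Let $T$ be a $(C,s)$-homogeneous, $B$-bounded turning tree of diameter $1$, where $s<Q$. Then there is a bi-Lipschitz embedding $f:T\to K$ whose constant depends only on $C$, $s$, $B$, and $K$. If $N=2$, it can be chosen to realize any given rotation system.
\end{prop}

After changing $C$ and rescaling, we may assume that $d$ is a diameter metric and that $\diam T\leq1/q$. If $N=2$, fix a rotation system. Let $\kappa$ and $\beta$ be as in Section \ref{sec:cut}. We choose the remaining constants in the following order. Put $c=(72\beta^2)^{-1}$, and fix an integer $D\geq Cc^{-s}+1$. With $c_0,k_0$ from Proposition \ref{prop:layout}, choose $k\geq k_0$ so that
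\begin{equation}\label{eq:k}
q^{-k}<c\qquad\text{and}\qquad C\bigl(q^k/(2c)\bigr)^s+1+2q^k\leq c_0q^{kQ}.
\end{equation}
This is possible because $Q>\max\{1,s\}$. Then choose $k'\geq k_1(K,D,k)$ with $q^{k-k'}\leq c/2$. Finally, put
\[ L=\max\{1/c,\ 4q^{Nk'}/\kappa\}. \]

\subsection{The inductive step}

\begin{definition}[Placed tiles]
A \emph{placed tile} is a tile $X$, together with a link $\la$ of size $\ell$ and an injection $f$ from $\partial X$ to the gates of $\la$, such that the following hold.
\begin{enumerate}
\item[(P1)] $\diam X\leq\ell$.
\item[(P2)] If $y,z\in\partial X$ are distinct, then either $d(y,z)\geq c\ell$, or $f(y),f(z)$ are the endpoints of $\la$ and $d(y,z)>|\la|/L$.
\item[(P3)] If $N=2$, then $f$ takes the cyclic order of $\partial X$ to the counterclockwise order on $\partial R(\la)$.
\end{enumerate}
We write $\ell(X)=\ell$ and $R(X)=R(\la)$.
\end{definition}

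\begin{lem}\label{lem:step}
A tile $X$ placed on an $n$-link $\la$ can be cut into finitely many tiles, its \emph{children}, that are placed on the links of a layout of depth $k'$ of a $k$-scheme on $\la$, one on each link. The loose ends of the scheme are the points of $\partial X$, and $\phi=f$. The boundary maps of the children combine to an injection into $\Lambda_{n+k'}$ that extends $f$.
\end{lem}

\begin{proof}
Put $\ell=q^{-n}$, $\ell_1=q^{-k}\ell$, $w=q^{-k'}\ell$, and $r_0=2c\ell_1$. Call $X$ \emph{stretched} if there are distinct $a,b\in\partial X$ with $d(a,b)\leq3\beta r_0$. Let $r=12\beta r_0$ if $X$ is stretched, and $r=r_0$ otherwise. In both cases
\[ 3\beta r\leq\ell_1<c\ell,\qquad w\leq r/4,\qquad r/2\geq c\ell_1. \]
If $X$ is stretched, then $d(a,b)\leq r/4$. Moreover, (P2) shows that $f(a),f(b)$ are the endpoints of $\la$ and that $d(a,b)>|\la|/L$. Apart from this pair, distinct points of $\partial X$ have distance greater than $3\beta r$.

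\emph{Necks and bodies.} Let $Z$ be given by Proposition \ref{prop:cut}. By (P1),
\[ \card Z\leq C(\ell/r_0)^s=C\bigl(q^k/(2c)\bigr)^s. \]
For $z\in Z$, choose $z'$ as in \eqref{eq:neck} and call $T(z,z')$ a \emph{neck}. The necks have distance at least $r/2$ from each other and at least $3r/4$ from $\partial X$. In particular, they lie in $X$. Cutting $X$ at all the points $z,z'$ produces the necks and $\card Z+1$ other tiles, which we call \emph{bodies}. Each body has diameter at most $3\beta r\leq\ell_1$ and contains at most one point of each neck.

If $X$ is not stretched, each body contains at most one point of $\partial X$, and its boundary is $c\ell_1$-separated.

If $X$ is stretched, then $[a,b]$ has distance at least $r/2$ from all necks. It lies in a single body $Y$, which contains no other point of $\partial X$. The remaining bodies are as in the previous paragraph. Let $\la_1,\dots,\la_u$ be the $k$-subdivision of $\la$, starting at $f(a)$. Since
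\[ \sum_i|\la_i|/L=|\la|/L<d(a,b), \]
Lemma \ref{lem:divide} gives double points $a=a_0,\dots,a_u=b$ with
\begin{equation}\label{eq:noloss}
d(a_{i-1},a_i)>|\la_i|/L.
\end{equation}
Cut $Y$ at $a_1,\dots,a_{u-1}$ into tiles $Y_i\supset[a_{i-1},a_i]$, and regard these as bodies in place of $Y$. Distinct points of $\partial Y_i$ have distance at least $c\ell_1$, except possibly for the pair $a_{i-1},a_i$.

\emph{The scheme.} In both cases, every body has at most $Cc^{-s}+1\leq D$ boundary points. Let $G$ be the diagram of our cutting, with each neck regarded as an edge between the two adjacent bodies. By (P3) and \textsection\ref{sec:tiles}, $G$ and $f$ form a $k$-scheme on $\la$. If $X$ is stretched, we give it the axis $Y_1,\dots,Y_u$. Since $u\leq2q^k$, inequality \eqref{eq:k} and Proposition \ref{prop:layout} provide a layout of depth $k'$.

Place each body $v$ on $\la_v$, sending its boundary points to the corresponding gates $g(v,e)$. We have already checked (P1). Condition (P2) follows from the separation estimates above, together with \eqref{eq:noloss} and (L1). Condition (P3) is (L4).

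It remains to place a neck $e=T(z,z')$. The arc $\g_e$ is a simple path in the grid $\Lambda_{n+k'}$, and it lies in at most three $n$-cubes. Its length is therefore at most $3q^{Nk'}w$, which is less than $L\kappa w\leq L\,d(z,z')$. Let $\la'_1,\dots,\la'_j$ be its links, starting at the gate assigned to $z$. Lemma \ref{lem:divide} gives double points $z=z_0,\dots,z_j=z'$ with $d(z_{i-1},z_i)>|\la'_i|/L$. Place $T(z_{i-1},z_i)$ on $\la'_i$, sending its two boundary points to the corresponding endpoints. Its diameter is at most $w$, so (P1)--(P3) hold.

The boundary maps agree at common points by construction. By (L1) and (L3), they combine to an injection into $\Lambda_{n+k'}$ that extends $f$.
\end{proof}

\subsection{The embedding}
The tile $T$ has empty boundary, so we can place it on any $1$-edge. Apply Lemma \ref{lem:step} repeatedly. From now on, tiles are the placed tiles obtained in this way. The map $f$ is defined consistently on all their boundary points. If $Y$ is a child of $X$, then
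\begin{equation}\label{eq:sizes}
R(Y)\subset R(X)\qquad\text{and}\qquad q^{-k'}\ell(X)\leq\ell(Y)\leq q^{-k}\ell(X).
\end{equation}
Moreover, $\diam R(X)\lesssim\ell(X)$, and $\partial X$ is $\ell(X)/L$-separated by (P2).

Given $x\in T$, choose tiles $T=X_0\supset X_1\supset\cdots$ containing $x$, each a child of the previous one. Let $f(x)$ be the unique point of $\bigcap_jR(X_j)$. It lies in $K$, because the tube of an $n$-link is covered by $n$-cells. If $x$ is never a cut point, the sequence is unique. Otherwise $x\in\partial X_j$ for all large $j$, and we recover the value already assigned to $x$. Thus $f:T\to K$ is well defined, and $f(X)\subset R(X)$ for every tile $X$.

\begin{lem}\label{lem:upper}
If $x\in X$ and $z\in\partial X$, then $|f(x)-f(z)|\lesssim d(x,z)$.
\end{lem}

\begin{proof}
Assume that $x\neq z$. Starting from $X$, pass repeatedly to the unique child containing $z$. Let $Y$ be the last of these tiles that contains $x$, and let $Y'$ be the next one. The arc $[z,x]\subset Y$ leaves $Y'$ through a boundary point other than $z$. Hence $d(x,z)\geq\ell(Y')/L\gtrsim\diam R(Y)\geq|f(x)-f(z)|$.
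\end{proof}

\begin{lem}\label{lem:lower}
If $x\in X$ and $\partial X\neq\emptyset$, then $\dist(x,\partial X)\lesssim\dist(f(x),\partial R(X))$.
\end{lem}

\begin{proof}
Let $Y$ be a proper descendant of $X$ whose tube meets $\partial R(X)$. We claim that there is $z\in\partial X\cap\partial Y$ such that $f(z)$ is an endpoint of the link of $Y$, and $R(Y)\cap\partial R(X)$ lies in the cap of $R(Y)$ at $f(z)$. For children of $X$ this is (L3). Suppose that it holds for $Y$, and let $Y'$ be a child of $Y$ whose tube meets $\partial R(X)$. Then $R(Y')$ meets the cap of $R(Y)$ at $f(z)$, and $f(z)$ is the only gate on that cap. By (L3), $Y'$ carries the loose end $z$, and $R(Y')\cap\partial R(Y)$ is the cap of $R(Y')$ at $f(z)$. The claim follows by induction.

We may assume that $x\notin\partial X$. In a nested sequence of descendants of $X$ containing $x$, let $Y$ be the first that misses $\partial X$, and write $\ell(Y)=q^{-n}$. The parent of $Y$ meets $\partial X$, so $\dist(x,\partial X)\lesssim q^{-n}$ by (P1) and \eqref{eq:sizes}. By the claim, $R(Y)$ and $\partial R(X)$ are disjoint. Both are unions of cubes or faces of the grid $\Lambda_{n+1}$, so their distance is at least $q^{-n-1}$. Since $f(x)\in R(Y)$, the lemma follows.
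\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:BL}]
Let $x,y\in T$ be distinct, and put $\delta=|f(x)-f(y)|$. Choose a tile $X$ that contains both points and has no child that does.

The arc $[x,y]$ contains at least one of the points at which $X$ was cut. If it contains more than one, then two consecutive ones lie on the boundary of the same child, and $d(x,y)\gtrsim\ell(X)\gtrsim\delta$. If it contains exactly one, say $z$, then each of $[x,z]$ and $[z,y]$ lies in a child with boundary point $z$. In that case Lemma \ref{lem:upper} gives $\delta\lesssim d(x,z)+d(z,y)\leq2d(x,y)$.

For the reverse inequality, choose children $X'\ni x$ and $X''\ni y$. Their tubes have disjoint interiors, so the segment from $f(x)$ to $f(y)$ meets both $\partial R(X')$ and $\partial R(X'')$. By Lemma \ref{lem:lower}, there are $z'\in\partial X'$ and $z''\in\partial X''$ with
\[ d(x,z')+d(y,z'')\lesssim\delta. \]
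If $z'=z''$, then $d(x,y)\lesssim\delta$. Otherwise, by Lemma \ref{lem:step}, $f(z')$ and $f(z'')$ are distinct points of a grid of mesh $q^{-k'}\ell(X)$. Using Lemma \ref{lem:upper}, we obtain
\[ d(x,y)\leq\ell(X)\lesssim|f(z')-f(z'')|\lesssim d(x,z')+\delta+d(y,z'')\lesssim\delta. \]
Thus $f$ is bi-Lipschitz, with a constant of the stated dependence.

Finally, let $N=2$, and consider three arcs that leave a branch point $x$ through distinct branches. The point $x$ is never a cut point. If $X\ni x$ is a small tile, the arcs therefore leave $X$ at three distinct points $z_1,z_2,z_3\in\partial X$. By Lemma \ref{lem:lower}, the arc $f([x,z_i])\subset R(X)$ meets $\partial R(X)$ only at $f(z_i)$. So the counterclockwise order of the three image arcs at $f(x)$ is that of the points $f(z_i)$ on $\partial R(X)$. By (P3), this is the prescribed order.
\end{proof}

\subsection{Sharpness}

\begin{lem}\label{lem:porous}
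If $T\subset K$ is a $B$-bounded turning tree, then $\dim_AT<Q$.
\end{lem}

\begin{proof}
We claim that, for some $j=j(B,K)$, every $n$-cell contains an $(n+j)$-cell that misses $T$. Suppose that all $(n+j)$-cells in some $n$-cell meet $T$. Rescale this cell to unit size, and let $\Gamma$ be the boundary of one of its two-dimensional faces. Each point of $\Gamma$ lies in one of these $(n+j)$-cells, and is thus within $\delta=\sqrt Nq^{-j}$ of $T$.

Divide $\Gamma$ into three arcs at three of its corners, and choose $x_1,x_2,x_3\in T$ within $\delta$ of these corners. Along each of the three arcs we find a chain of points of $T$, with steps at most $3\delta$, between the corresponding two points $x_i$. By bounded turning, each of $[x_1,x_2]$, $[x_2,x_3]$, $[x_3,x_1]$ lies within $(3B+1)\delta$ of the corresponding arc of $\Gamma$. These three arcs of $T$ have a common point, while the three arcs of $\Gamma$ do not. This is impossible for large $j$, which proves the claim.

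By iteration, $T$ meets at most $(q^{jQ}-1)^i$ of the $(n+ij)$-cells in any $n$-cell. Hence $\dim_AT\leq\log(q^{jQ}-1)/\log(q^j)<Q$.
\end{proof}

Bi-Lipschitz maps preserve bounded turning and Assouad dimension, so Proposition \ref{prop:BL} and Lemma \ref{lem:porous} prove Theorem \ref{thm:BL}. Corollary \ref{cor:RN} follows, because every compact subset of $\R^N$ is similar to a subset of $[0,1]^N$.

\section{Geodesic trees of small Assouad dimension}\label{sec:dim}

Bonk and Meyer \cite[Theorems 1.2 and 1.3]{BM20} proved that every quasiconformal tree is quasisymmetric to a geodesic tree, whose Hausdorff dimension can be taken close to $1$. We need the same statement for the Assouad dimension.

\begin{prop}\label{prop:dim}
For each $s>1$, every quasiconformal tree is quasisymmetrically equivalent to a geodesic tree of Assouad dimension at most $s$.
\end{prop}

By the result just quoted, we may start from a geodesic tree $(T,d)$. It is doubling, since quasisymmetric maps preserve this property. Let $D_0$ be as in Lemma \ref{lem:count}. We decompose $T$ into longest paths; related decompositions of finite trees are used in \cite{GKL,LNP}.

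Fix $o\in T$, and write $x\preceq y$ if $x\in[o,y]$. Each subtree has a least point for this order, its \emph{root}. Let $I_0$ be a longest arc starting at $o$, and put $T_{I_0}=T$ and $z_{I_0}=o$. Suppose that $I\subset T_I$ has been defined. The closure of each component of $T_I\setminus I$ is a subtree with root on $I$. In it, choose a longest arc $J$ starting at the root. Call $J$ a \emph{child} of $I$, and denote the subtree and its root by $T_J$ and $z_J$. Writing $|I|$ for length, we have $|J|\leq|I|$ and
\begin{equation}\label{eq:longest}
d(z_I,y)\leq|I|\qquad\text{for all }y\in T_I.
\end{equation}

Put $I^\circ=I\setminus\{z_I\}$, except that $I_0^\circ=I_0$. These sets are pairwise disjoint, and two of our arcs share at most one point. By Lemma \ref{lem:count} and compactness, only finitely many of them exceed any given positive length. An arc $[o,y]$ runs successively through sets $I_0^\circ,I_1^\circ,\dots$, each $I_{j+1}$ being a child of $I_j$. By \eqref{eq:longest}, these sets cover $[o,y)$.

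Let $g(I)$ be the generation of $I$, with $g(I_0)=0$, and put $g(x)=g(I)$ for $x\in I^\circ$. The function $g$ is non-decreasing for $\preceq$. We have
\begin{equation}\label{eq:gen}
g(v)\leq g(u)+D_0\qquad\text{if }u\preceq v\preceq y,\quad d(v,y)\geq t>0,\quad d(u,v)\leq4t.
\end{equation}
Indeed, the arcs of generations $g(u)+1,\dots,g(v)$ along $[o,v]$ meet $[u,v]$ and have length at least $t$ by \eqref{eq:longest}, so Lemma \ref{lem:count} applies.

Put $A=D_0\sum_{j\geq1}2^j2^{(1-j)s}<\infty$, choose $\tau\in(0,1)$ with $A\tau^s\leq1/2$, and define
\[ d'(x,y)=\int_{[x,y]}\tau^{g}\,d\mathcal H^1. \]
This is a metric with $d'\leq d$. By compactness it induces the same topology, and $(T,d')$ is a geodesic tree. If $E$ is a subtree with root $e$ and $d$-diameter $t$, then its $d'$-diameter satisfies
\begin{equation}\label{eq:diam}
\tfrac14\tau^{g(e)+D_0}t\leq\diam'E\leq\tau^{g(e)}t.
\end{equation}
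The upper bound is clear. For the lower bound, take $y\in E$ with $d(e,y)\geq t/2$, and apply \eqref{eq:gen} to $e$ and the midpoint of $[e,y]$.

\begin{lem}\label{lem:dim}
The tree $(T,d')$ has Assouad dimension at most $s$.
\end{lem}

\begin{proof}
Let $E$ be a closed $d'$-ball of radius $R$. It is a subtree; let $e$ be its root and $t$ its $d$-diameter. Let $\mathcal I$ be the family of our arcs $I$ for which $I^\circ$ meets $E$. Exactly one of them has $e\in I^\circ$. Every other $J\in\mathcal I$ has its parent $I$ in $\mathcal I$, and $z_J\in I\cap E$.

Put $b_I=\min\{|I|,t\}$ and $b_I'=\tau^{g(I)}b_I$. The arc $I\cap E$ has length at most $b_I$. By Lemma \ref{lem:count}, at most $2^jD_0$ children $J\in\mathcal I$ of $I$ satisfy $b_J\geq2^{-j}b_I$. All of them satisfy $b_J\leq b_I$. Summing over these children gives $\sum_Jb_J^s\leq Ab_I^s$, and so $\sum_J(b_J')^s\leq\frac12(b_I')^s$. By \eqref{eq:diam},
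\begin{equation}\label{eq:sum}
\sum_{I\in\mathcal I}(b_I')^s\leq2(\tau^{g(e)}t)^s\lesssim R^s.
\end{equation}

Let $0<r\leq R$, and let $S$ consist of $e$ and the arcs $I\cap E$ with $I\in\mathcal I$ and $b_I'\geq r$. Each of these arcs is covered by at most $2(b_I'/r)^s$ arcs of $d'$-length at most $r$. By \eqref{eq:sum}, $S$ is covered by $\lesssim(R/r)^s$ sets of $d'$-diameter at most $r$.

It remains to see that each $x\in E\setminus S$ has $d'$-distance less than $r$ from $S$. Follow $[e,x]$ until it first enters a set $I^\circ$ with $b_I'<r$. The point reached, which is $e$ or $z_I$, is in $S$. The rest of $[e,x]$ has $d$-length at most $b_I$ by \eqref{eq:longest}, and hence $d'$-length at most $b_I'<r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dim}]
Suppose that $d(x,y)\leq d(x,z)=t$, where $t>0$. Let $e$ be the root of $[x,y]\cup[x,z]$, and let $e'$ be the root of $[x,z]$. Then $e\preceq e'$ and $d(e,e')\leq2t$, and one of $x,z$ has distance at least $t/2$ from $e'$. By \eqref{eq:gen} and \eqref{eq:diam},
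\[ d'(x,y)\leq\tau^{g(e)}t\leq\tau^{g(e')-D_0}t\leq4\tau^{-2D_0}d'(x,z). \]
Both metrics are doubling, the second by Lemma \ref{lem:dim}. Therefore the identity map $(T,d)\to(T,d')$ is quasisymmetric.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Theorem \ref{thm:planar}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $s$ with $1<s<\min\{1+\e,\dim_A\SC_p\}$. By Proposition \ref{prop:dim}, the given tree is quasisymmetric to a geodesic tree $T'$ with $\dim_AT'\leq s$. Transport the rotation system to $T'$. Theorem \ref{thm:BL} gives a bi-Lipschitz embedding of $T'$ into $\SC_p$ that realizes it. The image has Assouad dimension at most $s$, and it is quasiconvex because $T'$ is geodesic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:planar}]
For (i), apply Theorem \ref{thm:main} with the rotation system that $T$ inherits from the plane. By \cite[Theorem 1.7]{IV}, a quasisymmetric embedding of a planar quasiconformal tree into $\R^2$ that preserves the counterclockwise order of the branches at every branch point extends to a quasiconformal map of $\R^2$. This extension is the required map.

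For (ii), take any comb $T_{\mathbf x}$, with the rotation system that puts all teeth on the same side of $[-1,1]$. By Lemma \ref{lem:comb} and Theorem \ref{thm:BL}, it is realized by a bi-Lipschitz embedding $f:T_{\mathbf x}\to\R^2$. Let $T=f(T_{\mathbf x})$, and suppose that $F(T)$ is semi-geodesic for some quasiconformal map $F$. Then $h=F\circ f$ is quasisymmetric.

Two arcs of a tree that have the same double point in their interiors coincide near that point. Hence the image of each tooth is locally straight, and so it is a line segment. Since $0$ is a double point, $h$ also maps a neighborhood of $0$ in $[-1,1]$ into a line. After an isometry of the plane, we may assume that this line is the real axis, that $h$ is increasing near $0$, and that for large $n$ the image of the $n$-th tooth leaves $h(x_n)$ at an angle $\theta_n\in(0,\pi)$.

Let $\delta_n=h(x_n)-h(x_{n+1})>0$, and let $l_n$ be the smaller of the lengths of the images of teeth $n$ and $n+1$. Since $x_n/x_{n-1}\to0$, quasisymmetry gives $\delta_n/l_n\to0$. Consider the points on these two segments at distance $l_n$ from their bases. Their distance is at most $\delta_n+l_n|\theta_n-\theta_{n+1}|$, while the arc between them has length at least $2l_n$. By quasiconvexity, there is $\alpha\in(0,\pi/2)$ such that $|\theta_n-\theta_{n+1}|\geq\alpha$ for all large $n$.

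If $\theta_{n+1}\leq\theta_n-\alpha$, the rays containing the two segments meet within distance $\delta_n/\sin\alpha$ of both bases. For large $n$ this is less than $l_n$, so the two segments would intersect. Therefore $\theta_{n+1}\geq\theta_n+\alpha$ for all large $n$, which contradicts $\theta_n<\pi$.
\end{proof}

\end{document}
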